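# Compact higher Teichmüller spaces of triangle groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the simple Lie groups $G$ for which some cocompact Fuchsian group has a higher Teichmüller component, that is, a non-rigid connected component of Anosov representations containing a Zariski dense one. They are exactly the non-compact simple groups which are not complex. The new components are compact modulo conjugation. They exist for triangle groups in every non-complex group without a $\Theta$-positive structure, including $\mathrm{SO}(n,1)$ for $n\geq4$, $\mathrm{Sp}(p,q)$, $\mathrm{SL}(n,\mathbb H)$, $F_{4(-20)}$ and $E_{6(-26)}$.

The proof uses the Eichler–Shimura isomorphism to find isolated points in relative character varieties of a cusped triangle group. We then fill the cusp.

## 1. Introduction

Let $\Gamma$ be a cocompact Fuchsian group, possibly with torsion, and let $G$ be a connected non-compact simple Lie group with trivial center. We call a connected component $\mathcal C$ of $\mathrm{Hom}(\Gamma,G)$ a *higher Teichmüller component* if

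- all representations in $\mathcal C$ are Anosov with respect to one proper parabolic subgroup,
- $\mathcal C$ contains a Zariski dense representation,
- $\mathcal C$ is not a single conjugacy class.

The first condition makes every representation in $\mathcal C$ discrete and faithful. The other two, as in [BK], discard components inherited from smaller groups and rigid representations.

For closed surface groups, the known examples are the Hitchin components [Hi, La, FG], the maximal components in tube type [BIW], and the other components of $\Theta$-positive representations [GW, BCGGO, GLW, BP]. Hitchin components of groups with torsion are studied in [ALS]. In all these cases $G$ carries a $\Theta$-positive structure in the sense of Guichard and Wienhard, and for surface groups this structure is expected to be necessary [Wi]. Non-existence is known, for instance, for $\mathrm{Sp}(p,q)$ and $\mathrm{SL}(n,\mathbb H)$; see the introduction of [BCGGO].

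Components of a very different kind occur in genus zero. Deroin–Tholozan [DT] and Tholozan–Toulisse [TT] found compact components in relative character varieties of punctured spheres into Hermitian groups. Their representations send every simple closed curve to an element with eigenvalues of modulus one.

On a sphere with three cone points the two phenomena turn out to be compatible. This leads to a complete list of the groups in which higher Teichmüller components exist.

**Theorem 1.** *Let $G$ be a connected non-compact simple Lie group with trivial center. There is a cocompact Fuchsian group $\Gamma$ such that $\mathrm{Hom}(\Gamma,G)$ has a higher Teichmüller component if and only if $G$ is not a complex Lie group.*

The main part of this statement is the following construction. Write
$$\Gamma_{\ell,m,N}=\langle a,b\mid a^\ell=b^m=(ab)^N=1\rangle .$$

**Theorem 2.** *Assume that the Lie algebra of $G$ is Hermitian and different from $\mathfrak{sl}_2(\mathbb R)$, or is one of*
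$$\mathfrak{so}(n,1)\ (n\ge4),\quad \mathfrak{sp}(p,q)\ (p\geq q\geq 1),\quad \mathfrak{sl}_n(\mathbb H)\ (n\geq2),\quad \mathfrak f_{4(-20)},\quad \mathfrak e_{6(-26)} .$$
*Let $\ell$ be large, and let $m$ be large compared with $\ell$. Then, for every large enough $N$ prime to $m$, the space $\mathrm{Hom}(\Gamma_{\ell,m,N},G)$ has a higher Teichmüller component $\mathcal C$ such that $\mathcal C/G$ is compact.*

In rank one, Anosov means convex cocompact, and we obtain:

**Corollary 1.1.** *For every $n\geq4$, real hyperbolic $n$-space has a Zariski dense convex cocompact group of isometries which is not locally rigid, and all of whose continuous deformations, however large, are faithful and convex cocompact. The same holds for complex and quaternionic hyperbolic spaces of dimension at least $2$, and for the octonionic plane.*

*Remark 1.2.* For complex groups our proof uses the Anosov property. It does not exclude components whose representations are only discrete and faithful. We also do not decide which non-Hermitian $\Theta$-positive groups have *compact* higher Teichmüller components.

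The proof of Theorem 2 starts with the triangle group of type $(\ell,m,\infty)$, embedded in $G$ through a root $\mathrm{SL}_2(\mathbb R)$ and twisted by a character with values in a compact torus. Deformations which keep the conjugacy class of the cusp are obstructed by a cup product. Goldman introduced this obstruction [Go], and Kim and Pansu used its definiteness to study the flexibility of surface groups [KP]. Here it is a signed sum of Petersson norms, and a good choice of twist kills all cusp forms of the wrong sign. The representation is then isolated in its relative character variety, so nearby relative character varieties have small compact components. When the cusp is sent to a suitable element of large finite order, all representations in such a component are Anosov. Two families need more work: $E_{6(-26)}$ and $\mathrm{SL}(n,\mathbb H)$.

Dehn filling in semisimple groups has been developed by Weisman [We]; we prove directly the case we need. Botós and Grossi [BG] constructed two-dimensional families of discrete representations of triangle groups in $\mathrm{PU}(2,1)$.

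### Structure of the article

Section 2 fixes notation, and Section 3 proves the filling lemma. Section 4 gives a criterion for compact components in terms of roots, which is checked in Section 5. Section 6 treats $\mathrm{SL}(n,\mathbb H)$ for $n\geq4$ and completes the proof of Theorem 2. Theorem 1 is proved in Section 7.

## 2. Character varieties and Anosov representations

### 2.1. Irreducible representations

A representation $\rho$ of a finitely generated group into $G$ is *irreducible* if its image lies in no proper parabolic subgroup. Equivalently, the displacement function of the generators is proper on the symmetric space. By convexity, it is then uniformly proper near $\rho$. Hence irreducible representations form an open set on which $G$ acts properly, and the conjugates of a compact set of irreducible representations form a closed subset of the whole representation space.

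We also use three standard facts. A representation with reductive Zariski closure and compact centralizer is irreducible. A real algebraic subgroup containing an irreducible representation is reductive. Zariski density is an open condition.

### 2.2. Anosov representations

Let $V$ be an irreducible $G$-module containing a line whose stabilizer is a proper parabolic subgroup $P$. Let $s_1\geq s_2$ denote the two largest singular values on $V$. By [KLP, BPS, GGKW], a representation $\rho:\Gamma\to G$ is $P$-Anosov if and only if there are $C,\lambda>0$ such that
$$s_1(\rho(\gamma))/s_2(\rho(\gamma))\geq Ce^{\lambda|\gamma|}\qquad(\gamma\in\Gamma).$$
Such a representation is discrete with finite kernel. It is therefore faithful when $\Gamma$ is cocompact Fuchsian.

### 2.3. Triangle groups

Let $\Delta=\langle a,b\mid a^\ell=b^m=1\rangle$ and $c=ab$, and write $\Gamma_N=\Gamma_{\ell,m,N}$. For large $N\leq\infty$, choose $a_N,b_N\in\mathrm{SL}_2(\mathbb R)$ of positive trace, acting on the hyperbolic plane $\mathbf H^2$ as counterclockwise rotations of angles $2\pi/\ell$ and $2\pi/m$, such that $c_N=a_Nb_N$ has trace $-2\cos(\pi/N)$. We arrange that $(a_N,b_N)\to(a_\infty,b_\infty)$. These matrices define Fuchsian representations $j_N$ of $\Gamma_N$ and $j_\infty$ of $\Delta$.

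The components of $\mathrm{Hom}(\Delta,G)$ are products of two conjugacy classes, so they are smooth. Put $\Phi(\rho)=\rho(c)$. The image of $d\Phi$ is $\mathrm{Im}(1-\mathrm{Ad}\rho(a))+\mathrm{Ad}\rho(a)\,\mathrm{Im}(1-\mathrm{Ad}\rho(b))$. Its orthogonal for the Killing form $\langle\, ,\rangle$ is the centralizer of $\rho$ in $\mathfrak g$. Thus $\Phi$ is a submersion at representations with finite centralizer.

Let $H^1_{\rm par}(\Delta,\mathfrak g_\rho)$ be the space of cohomology classes vanishing on $\langle c\rangle$. If $\rho$ has finite centralizer and $\rho(c)$ is regular, the representations sending $c$ to the class of $\rho(c)$ form a manifold near $\rho$. Modulo conjugation, its dimension is
$$\dim H^1_{\rm par}(\Delta,\mathfrak g_\rho)=\dim G-\dim Z_G(\rho(a))-\dim Z_G(\rho(b))-\mathrm{rk}\,\mathfrak g_{\mathbb C}.\tag{1}$$

## 3. Dehn filling

**Lemma 3.1.** *Let $\iota:\mathrm{SL}_2(\mathbb R)\to G$ be non-trivial, and let $M$ be a compact subgroup commuting with its image. Let $\rho_0\in\mathrm{Hom}(\Delta,G)$ satisfy $\rho_0(a)\in\iota(a_\infty)M$ and $\rho_0(b)\in\iota(b_\infty)M$. There are a proper parabolic subgroup $P$, a neighborhood $\mathcal U$ of $\rho_0$ and an integer $N_0$ with the following property. If $N\geq N_0$ and $\rho\in\mathcal U$ satisfies*
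$$\rho(c)\in\iota(c_N)M,\qquad \rho(c)^N=1,$$
*then $\rho$ is a $P$-Anosov representation of $\Gamma_N$.*

*Proof.* We may assume that $\iota(-1)\in M$. Put $g_r=\mathrm{diag}(e^{r/2},e^{-r/2})$.

The standard fundamental quadrilaterals of $j_N$ converge to that of $j_\infty$. Fix an interior point $o$ of the limit. Let $D_N$ be the disc of points moved less than $\epsilon_0$ by $c_N$. For small $\epsilon_0$ and all large $N$, its distinct translates are at distance more than $2$ from each other and from $o$. Call their complement the thick part. The truncated quadrilaterals are uniformly bounded and uniformly bi-Lipschitz to the limiting one. So two tiles joined by a path of length at most $2$ in the thick part differ by a word of length bounded independently of $N$.

Let $\gamma\in\Gamma_N$ with $R=d(o,j_N(\gamma)o)\geq1$. Cut the segment $[o,j_N(\gamma)o]$, at points of the thick part, into $n$ pieces which each spend a time between $1$ and $2$ in the thick part. Each piece meets at most one disc. Recording the tiles containing the cut points, we obtain $\gamma=\gamma_1\cdots\gamma_n$ with
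$$\gamma_i\in F\langle c\rangle F,\qquad j_N(\gamma_i)=\pm h_{i-1}g_{r_i}h_i^{-1},\qquad r_i\geq1,\qquad\sum r_i=R .$$
Here $F\subset\Delta$ is finite, the $h_i$ lie in a compact set, and both sets are independent of $N$.

Every power $\rho(c^k)$ lies exactly in $\iota(c_N^k)M$. Therefore
$$\rho(\gamma_i)=e_i\,\iota(h_{i-1}g_{r_i}h_i^{-1})\,m_i\,e_i',$$
where $m_i\in M$, and $e_i,e_i'$ are uniformly close to $1$ when $\mathcal U$ is small and $N_0$ is large. Move the $m_i$ to the right. Up to bounded factors on both sides, $\rho(\gamma)$ becomes
$$\Pi=u_1\iota(g_{r_1})\cdots u_n\iota(g_{r_n}),$$
with all $u_i$ within some $\epsilon$ of $1$. We can make $\epsilon$ as small as we wish.

Let $E$ be the top eigenspace of $\mathrm{Ad}\,\iota(g_1)$, and let $V$ be the irreducible submodule of $\Lambda^{\dim E}\mathfrak g$ generated by the line $\Lambda^{\dim E}E$. Let $P$ be the stabilizer of this line. On $V$, the two largest eigenvalues of $\iota(g_r)$, counted with multiplicity, are $e^{\lambda_1r}>e^{\lambda_2r}$. For small $\epsilon$, every factor $u_i\iota(g_{r_i})$ preserves a fixed cone around the top eigenline. This gives $s_1(\Pi)\geq e^{\lambda_1R-C\epsilon n}$. Taking norms on $\Lambda^2V$ gives $s_1s_2(\Pi)\leq e^{(\lambda_1+\lambda_2)R+C\epsilon n}$.

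Since $n\leq R$, the ratio $s_1/s_2$ grows exponentially in $R$ when $\epsilon$ is small. Finally, $R$ is comparable to word length in $\Gamma_N$. ∎

## 4. Compact components

### 4.1. The model representation

We fix a subgroup $G'\subset G$ with a compact Cartan subgroup $T_K$. Either $G'=G$, or $(G,G')$ is one of
$$(\mathrm{SO}_0(2r+1,1),\mathrm{SO}_0(2r,1))\ \ (r\geq2),\qquad(\mathrm{PSL}_3(\mathbb H),\mathrm{PSp}(2,1)),\qquad(E_{6(-26)},F_{4(-20)}).$$
In these three cases $\mathfrak g=\mathfrak g'\oplus\mathfrak v$, where $\mathfrak v$ is a non-trivial irreducible $\mathfrak g'$-module of smaller dimension and $[\mathfrak v,\mathfrak v]=\mathfrak g'$. Choose a Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$, compatible with $\mathfrak g'$, such that $T_K\subset K$. Then $T_K$ is a maximal torus of $K$.

Let $\Lambda$ be the cocharacter lattice of $T_K$. For $X\in\Lambda\otimes\mathbb R$, let $e(X)\in T_K$ be the element acting on each weight $\beta$ by $e^{2\pi i\beta(X)}$.

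A non-compact root $\alpha$ of $G'$ determines a homomorphism $\iota:\mathrm{SL}_2(\mathbb R)\to G'$. We normalize it so that the counterclockwise rotation of angle $\theta$ about $i$ is sent to $e(\theta\alpha^\vee/4\pi)$. Choose $A,B\in\Lambda$ with
$$\alpha(A)=\alpha(B)=1,$$
and put $A'=A-\alpha^\vee/2$ and $B'=B-\alpha^\vee/2$. The group $T=\ker\alpha\subset T_K$ is a torus commuting with $\iota$. The *model representation* is
$$\rho_0(a)=\iota(a_\infty)\,e(A'/\ell),\qquad\rho_0(b)=\iota(b_\infty)\,e(B'/m).$$
These elements are conjugate to $e(A/\ell)$ and $e(B/m)$, so $\rho_0$ is a representation of $\Delta$. We have $\rho_0(c)=\iota(c_\infty)t_0$ with $t_0\in T$. From now on, $\ell$ is large in terms of $A$ and $B$, and $m$ is large in terms of $\ell$.

Decompose $\mathfrak g_{\mathbb C}$ into mutually orthogonal irreducible $\mathrm{SL}_2\times T$-modules stable under the Cartan involution. We call them *strings*. A string has $T_K$-weights $\beta,\beta+\alpha,\dots,\beta+k\alpha$, where $k=-\beta(\alpha^\vee)$. Its *midpoint* is $w=\beta+k\alpha/2$. We call it *compact* or *non-compact* according as its lowest weight vector lies in $\mathfrak k_{\mathbb C}$ or in $\mathfrak p_{\mathbb C}$. We assume that $k\leq2$ for all strings, as will be the case in the examples.

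The eigenvalue of $\mathrm{Ad}\rho_0(c)$ on a string is $(-1)^ke^{2\pi i(w(A)/\ell+w(B)/m)}$. Note that $w(A)\notin\mathbb Z$ when $k=1$. Hence the generalized $1$-eigenspace is the centralizer $\mathfrak l$ of $A'$ and $B'$. We assume:

**(C1)** $\mathfrak l$ is a direct sum of ideals $\mathfrak s\oplus\mathfrak m$, where $\mathfrak s\simeq\mathfrak{sl}_2(\mathbb F)$, with $\mathbb F=\mathbb R$ or $\mathbb C$, contains $\iota(\mathfrak{sl}_2(\mathbb R))$, and $[\mathfrak m,\mathfrak m]$ is compact.

Then $\mathfrak m$ is the centralizer of $\rho_0$ in $\mathfrak g$. The corresponding connected group is $M\times\mathbb R^d$, where $M$ is compact with maximal torus $T$. If $d=0$, then $\rho_0$ is irreducible. Condition (C1) passes to $G'$, where $\mathbb F=\mathbb R$ and $d=0$.

Extend $\iota$ to $\mathrm{SL}_2(\mathbb F)$. Since $1-\mathrm{Ad}\rho_0(c)$ is invertible on $\mathfrak l^\perp$, the formula
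$$g=e^X\iota(x)\,y\,e^{-X},\qquad X\in\mathfrak l^\perp,\quad x\in\mathrm{SL}_2(\mathbb F),\quad y\in M\times\mathbb R^d,\tag{2}$$
gives coordinates on $G$ near $\rho_0(c)$, centered at $(0,c_\infty,t_0)$.

**Lemma 4.1.** *The following hold near $\rho_0(c)$.*

1. *The characteristic polynomial $\chi_g$ of $\mathrm{Ad}(x)$ on $\mathfrak s$ divides that of $\mathrm{Ad}(g)$, and depends only on the $G$-conjugacy class of $g$.*
2. *If $\chi_g$ is the polynomial of $c_N$, with $N\leq\infty$, then $g$ is conjugate to $\iota(c_N)y$ by an element which tends to $1$ as $g\to\rho_0(c)$.*
3. *Let $t\in T$ be close to $t_0$. If $g$ is close enough to $\iota(c_\infty)t$ and has the same characteristic polynomial on $\mathfrak g$, then the two elements are conjugate.*

*Proof.* The algebra $\mathrm{Ad}(e^X)\mathfrak l$ is the spectral subspace of $\mathrm{Ad}(g)$ for the eigenvalues near $1$, and $\mathrm{Ad}(e^X)\mathfrak s$ is its only non-compact simple ideal. This proves the first claim. Near $c_\infty$, the trace is a submersion whose fibers are locally conjugacy classes. This proves the second.

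For the third, $\chi_g$ can take only finitely many values, so it is the polynomial of $c_\infty$. Thus $g$ is conjugate to $\iota(c_\infty)y$ with $y\in T\times\mathbb R^d$ close to $t$. Each weight of $T\times\mathbb R^d$ on $\mathfrak g_{\mathbb C}$ has finitely many possible values at $y$. Hence $y=t$. ∎

### 4.2. Cup products and cusp forms

Let $\sigma\in\mathrm{Hom}(\Delta,G)$ fix a vector $F\in\mathfrak g$. A class in $H^1_{\rm par}(\Delta,\mathfrak g_\sigma)$ is represented by a closed equivariant $1$-form $\eta$ on $\mathbf H^2$ with compact support modulo $j_\infty(\Delta)$. The cup product gives a quadratic form
$$Q_F([\eta])=\int_{j_\infty(\Delta)\backslash\mathbf H^2}\langle F,[\eta\wedge\eta]\rangle .$$

**Lemma 4.2.** *If $Q_F$ is positive definite, then every $\rho$ close to $\sigma$ with $\rho(c)$ conjugate to $\sigma(c)$ is conjugate to $\sigma$.*

*Proof.* Suppose not. After small conjugations, we find $\rho_n\to\sigma$ with $\rho_n\ne\sigma$ and $\rho_n(c)=\sigma(c)$, lying in a transversal to the orbit $Z_G(\sigma(c))\cdot\sigma$. A limiting direction is a non-zero cocycle $u$ with $u(c)=0$. It is not a coboundary, because coboundaries vanishing at $c$ are tangent to that orbit.

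For $\rho$ near $\sigma$, choose maps $h_\rho:\mathbf H^2\to G$, depending smoothly on $\rho$, such that $h_\sigma=1$ and
$$h_\rho(\gamma z)=\rho(\gamma)h_\rho(z)\sigma(\gamma)^{-1}.$$
One takes them constant near the fixed points of $a$ and $b$, and extends over a fundamental domain. We can require that $h_\rho=1$ on a fixed horodisc of $c$ whenever $\rho(c)=\sigma(c)$.

The forms $\eta_n=h_{\rho_n}^{-1}dh_{\rho_n}$ are then $\sigma$-equivariant, have support in a fixed compact set modulo $\Delta$, and satisfy $d\eta_n+\frac12[\eta_n\wedge\eta_n]=0$. By Stokes' formula, $\int\langle F,[\eta_n\wedge\eta_n]\rangle=0$. Rescaling and passing to the limit gives $Q_F([u])=0$, a contradiction. ∎

We now compute this form at $\rho_0$. Call a string *active* in the following cases:

- $k=0$, $\beta(A)\neq0$ and $\beta(B)>0$;
- $k=1$, and $\beta(A)>0$ or $\beta(B)>0$;
- $k=2$, and $\beta(A)>0$, or $\beta(B)>0$, or $(w(A),w(B))$ is lexicographically negative.

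Let $f\in\Lambda\otimes\mathbb R$ satisfy $\alpha(f)=0$. Then $F=if$ lies in $\mathrm{Lie}(T)$ and is fixed by $\rho_0$. Call a string *good* if it is non-compact with $\beta(f)>0$, or compact with $\beta(f)<0$.

**Proposition 4.3.** *The space $H^1_{\rm par}(\Delta,\mathfrak g_{\rho_0})$ is a $Q_F$-orthogonal sum of non-zero complex vector spaces indexed by the active strings. The torus $T$ acts on each of them by the weight $\beta$. The form $Q_F$ is positive definite on the summands indexed by good strings.*

*Proof.* On the preimage of $j_\infty(\Delta)$ in $\mathrm{SL}_2(\mathbb R)$, the module $\mathfrak g$ is a sum of modules $\mathrm{Sym}^k(\mathbb R^2)\otimes U_k$, where $U_k$ has finite image. For each string, consider the equivariant forms
$$\omega=\varphi(z)\,(z,1)^k\,dz$$
with values in that string, where $\varphi$ is holomorphic and vanishes at the cusp. The Eichler–Shimura theorem [Sh, Theorem 8.4] states that $\omega\mapsto[\mathrm{Re}\,\omega]$ is an $\mathbb R$-linear isomorphism from the sum of these spaces onto $H^1_{\rm par}$.

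Cusp forms decay exponentially, so they can be used to compute $Q_F$. The vector $v(z)=(z,1)^k$ is a lowest weight vector for the rotations about $z$. Different strings are orthogonal, and on one string we find
$$Q_F(\mathrm{Re}\,\omega)=\beta(f)\int|\varphi|^2\,\langle v,\bar v\rangle\,dx\,dy .$$
The factor $\langle v,\bar v\rangle$ is positive for a non-compact string and negative for a compact one.

It remains to see when there are non-zero cusp forms. For $t\in\mathbb R$, let $\{t\}\in(0,1]$ be congruent to $t$ modulo $1$. Equivariance at the fixed point of $a$ shows that the smallest allowed order $n_a$ of $\varphi$ there satisfies $(n_a+1)/\ell=\{\beta(A)/\ell\}$. The same holds at $b$. The weighted number of zeros of $\varphi$ is $\frac{k+2}2(1-\frac1\ell-\frac1m)$. Since the quotient has genus zero, cusp forms exist exactly when the order left for the cusp is positive. This order is
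$$\frac{k+2}2\Big(1-\frac1\ell-\frac1m\Big)-\frac{n_a}\ell-\frac{n_b}m=\frac k2-1+\nu-\frac{w(A)}\ell-\frac{w(B)}m,$$
where $\nu$ counts the positive numbers among $\beta(A),\beta(B)$. For $m\gg\ell\gg1$, it is positive exactly for active strings. ∎

### 4.3. Zariski dense deformations

In this subsection we work in $G'$. For $\rho$ near $\rho_0$, the elements $\rho(a)$ and $\rho(b)$ have logarithms conjugate to $2\pi iA/\ell$ and $2\pi iB/m$. Since $\ell$ and $m$ are large, these logarithms act on $\mathfrak g'$ as polynomials in $\mathrm{Ad}\rho(a)$ and $\mathrm{Ad}\rho(b)$.

In particular, the centralizer of $\rho_0$ in $G'$ is the centralizer of $\iota$, $A'$ and $B'$. It is stable under the Cartan involution and has Lie algebra in $\mathfrak k$, so it lies in $K$. Centralizers of tori in compact connected groups are connected, so it lies in $T_KM$. It is therefore equal to $M$. We assume:

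**(C2)** Some vector of $H^1_{\rm par}(\Delta,\mathfrak g'_{\rho_0})$ has trivial stabilizer in $M$.

If $M=T$, this holds as soon as $\alpha$ and the lowest weights of the active strings generate the root lattice of $G'$. If $[\mathfrak m,\mathfrak m]=\mathfrak{su}(n)$, it suffices in addition that $H^1_{\rm par}$ contain $n$ copies of the standard module, or $n$ copies of its dual, twisted by characters. Indeed, $n$ generic lines of $\mathbb C^n$ have trivial stabilizer in $\mathrm{PU}(n)$.

Let $\mathcal P$ be the set of $\rho\in\mathrm{Hom}(\Delta,G')$ near $\rho_0$ for which the coordinate $x$ of $\rho(c)$ in (2) has trace $-2$.

**Lemma 4.4.** *Assume (C1) and (C2). Then $\mathcal P$ has a dense subset consisting of Zariski dense representations into $G'$ for which $\rho(c)$ is conjugate to $\iota(c_\infty)t$, with $t$ a topological generator of $T$.*

*Proof.* The function $\mathrm{tr}\,x$ is conjugation invariant. Its differential at $\rho_0$ is non-zero, as one sees by moving the fixed points of $a_\infty$ and $b_\infty$ apart. So $\mathcal P$ meets a slice at $\rho_0$ in an $M$-invariant hypersurface whose tangent space contains $H^1_{\rm par}$. By (C2) and the principal orbit theorem, representations with trivial centralizer are open and dense in $\mathcal P$. At these points $\Phi$ is a submersion. After a further perturbation and a conjugation, we have $\rho(c)=\iota(c_\infty)t$ with $t$ as stated.

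Let $H\subset G'_{\mathbb C}$ be the algebraic group generated by the one-parameter groups of $\log\rho(a)$ and $\log\rho(b)$. It is connected. It contains the image of the irreducible representation $\rho$, so it is reductive. By the Jordan decomposition of $\rho(c)^2$, it contains $T$ and a non-trivial unipotent element commuting with $T$. Thus $Z_H(T)$ is a non-abelian connected reductive subgroup of $\iota(\mathrm{SL}_2(\mathbb C))T_{\mathbb C}$ containing $T$. It follows that $H\supset T_K$.

A proper connected reductive subgroup of maximal rank in an adjoint simple group has non-trivial center [BdS]. If $H$ were proper, a non-trivial torsion element of its center would lie in $T_K$ and centralize $\rho$. Hence $H=G'_{\mathbb C}$. The Lie algebra of the Zariski closure of $\rho(\Delta)$ is non-zero and is normalized by the two logarithms. It is therefore all of $\mathfrak g'$. ∎

### 4.4. A compactness criterion

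Put $\delta(G)=\dim G-\dim Z_G(A)-\dim Z_G(B)-\mathrm{rk}\,\mathfrak g_{\mathbb C}$. Our last two conditions are:

**(C3)** $\delta(G')>0$, and $\delta(G)>\delta(G')$ if $G\neq G'$.

**(C4)** There is $f$ with $\alpha(f)=0$ such that one of the following holds.

- (a) $d=0$ and every active string is good.
- (b) The centralizer $\mathfrak g_1$ of $f$ contains $\mathfrak l$ and equals $\mathfrak{sl}_3(\mathbb C)\oplus\mathfrak m_1$, with $\mathfrak m_1\subset\mathfrak m\cap\mathfrak k$ and $\mathfrak{sl}_3(\mathbb C)\cap\mathfrak g'=\mathfrak{su}(2,1)$. The cocharacter $A$ vanishes on exactly one pair of opposite roots of this $\mathfrak{su}(2,1)$, and $B$ on none. Every active string outside $\mathfrak g_1$ is good.

**Proposition 4.5.** *Assume (C1)–(C4), and let $\mathcal U$ be a neighborhood of $\rho_0$ in $\mathrm{Hom}(\Delta,G)$. For every large $N$, there is a connected component $\mathcal C_N$ of $\mathrm{Hom}(\Gamma_N,G)$ such that:*

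1. *$\mathcal C_N/G$ is compact and has an open subset of dimension $\delta(G)>0$;*
2. *every element of $\mathcal C_N$ is conjugate to some $\rho\in\mathcal U$ with $\rho(c)\in\iota(c_N)M$;*
3. *there are Zariski dense $\rho_N\in\mathcal C_N$ converging to a Zariski dense representation $\rho_\infty$ of $\Delta$.*

*In particular, by Lemma 3.1, $\mathcal C_N$ is a higher Teichmüller component if $\mathcal U$ is small.*

*Proof.* **Step 1: an isolated point.** We first find $\sigma\in\mathcal P$, arbitrarily close to $\rho_0$, such that $\sigma(c)\in\iota(c_\infty)T$, $\sigma$ is irreducible in $G$ and fixes $F=if$, and $Q_F$ is positive definite on $H^1_{\rm par}(\Delta,\mathfrak g_\sigma)$. In case (a), take $\sigma=\rho_0$ and use Proposition 4.3.

In case (b), the projection of $\rho_0$ to $\mathrm{PU}(2,1)$ is a model representation for that group. It satisfies (C1). It satisfies (C2) because $B$ is regular, so that one of the strings with $k=1$ is active. By Lemma 4.4, we can conjugate $\rho_0(a)$ and $\rho_0(b)$ separately by small elements of $\mathrm{SU}(2,1)$ to obtain $\sigma$ with Zariski dense projection and with $\sigma(c)\in\iota(c_\infty)T$.

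The element $\sigma(c)$ has no fixed vector in $\mathfrak g_1^\perp$. So the centralizer of $\sigma$ has Lie algebra $\mathfrak m_1$. Since the Zariski closure of $\sigma$ is reductive, $\sigma$ is irreducible. Now consider the three summands of $\mathfrak g$.

- $H^1(\Delta,\mathfrak m_1)=0$, because the action is trivial and $\Delta$ is generated by torsion elements.
- $H^1_{\rm par}(\Delta,\mathfrak{sl}_3(\mathbb C))$ has complex dimension $8-4-2-2=0$ by (1).
- On $\mathfrak g_1^\perp$ we have $H^1_{\rm par}=H^1$. This space has constant dimension, and it varies continuously with $\sigma$, together with $Q_F$.

The form on the last space is positive definite at $\rho_0$, hence at $\sigma$.

Let $\mathfrak X$ be the locally compact Hausdorff space of conjugacy classes of irreducible representations $\Delta\to G$. Let $\kappa[\rho]$ be the characteristic polynomial of $\mathrm{Ad}\rho(c)$. By Lemmas 4.1(3) and 4.2, the point $[\sigma]$ is isolated in its fiber of $\kappa$. Choose a small compact neighborhood $\mathcal D$ of $[\sigma]$ whose boundary misses this fiber. Its boundary then misses all nearby fibers.

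**Step 2: a Zariski dense point.** Lemma 4.4 gives $\rho'$, Zariski dense in $G'$, with $[\rho']$ close to $[\sigma]$ and $\rho'(c)=\iota(c_\infty)t$. By (C1), this element is regular in both $G'$ and $G$. If $G=G'$, put $\rho_\infty=\rho'$.

Otherwise, $\rho'$ has finite centralizer in $G$, and $\mathfrak g'$ is the only non-zero proper subalgebra that it preserves. Consider a nearby representation with the same conjugacy class at $c$. If it is not Zariski dense, the Lie algebra of its closure is close to $\mathfrak g'$ in a Grassmannian. Semisimple subalgebras are rigid, so the representation is conjugate into $G'$ by a small element. By (1) and (C3), such representations form a subset of smaller dimension. We can therefore choose a Zariski dense $\rho_\infty$ near $\rho'$ with $\rho_\infty(c)=\iota(c_\infty)t$.

**Step 3: filling the cusp.** We have $\iota(c_N)^N=\iota(\pm1)\in T$. So the elements $t_N\in T$ with $(\iota(c_N)t_N)^N=1$ form a coset of the $N$-torsion of $T$, and we can choose $t_N\to t$. Since $\Phi$ is a submersion at $\rho_\infty$, there are $\rho_N\to\rho_\infty$ with $\rho_N(c)=\iota(c_N)t_N$. They factor through $\Gamma_N$, and are Zariski dense for large $N$.

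Let $\mathcal C_N$ be the component of $\rho_N$. The conjugacy class of $\rho(c)$ is constant on it. By Section 2.1, the preimage of $\mathcal D$ is closed in $\mathrm{Hom}(\Delta,G)$. By Step 1, $\mathcal C_N$ misses the preimage of $\partial\mathcal D$. Hence $\mathcal C_N/G$ is a closed subset of $\mathcal D$, and is compact. Its dimension at $\rho_N$ is $\delta(G)$ by (1).

Every element of $\mathcal C_N$ has a conjugate close to $\rho_0$. By Lemma 4.1(1), the polynomial $\chi_{\rho(c)}$ defines a continuous function on $\mathcal C_N/G$ with finitely many values, so it is constant. By Lemma 4.1(2), a further small conjugation gives $\rho(c)=\iota(c_N)y$. The element $y$ has finite order, so it lies in $M$. ∎

## 5. Examples

We now check (C1)–(C4). Strings are named by their lowest weights. Strings with midpoint $0$ are never active, and we leave them out.

### 5.1. Hermitian groups

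Let $\mathfrak g\ne\mathfrak{sl}_2(\mathbb R)$ be Hermitian, with $\mathfrak p_{\mathbb C}=\mathfrak p^+\oplus\mathfrak p^-$. Let $J\in\Lambda$ take the value $\pm1$ on the roots of $\mathfrak p^\pm$ and $0$ on compact roots. Let $\alpha$ be a long root of $\mathfrak p^+$, so that the strings to consider have $k\leq1$.

The vector $f_0=\alpha^\vee/2-J$ vanishes on $\alpha$ and on the compact roots orthogonal to $\alpha$. It is positive on every root of $\mathfrak p^-$ other than $-\alpha$. Adding to $J$ a large generic element of $\Lambda\cap\ker\alpha$ in a direction close to $f_0$, we obtain a regular $A$ with $\alpha(A)=1$ which is positive on those roots. Take $B=A$ and $f=f_0-\epsilon A'$, with $\epsilon>0$ small.

Condition (C1) holds with $M=T$. If $k=1$, then either $\beta$ is a root of $\mathfrak p^-$, or $\beta$ is compact and $\beta+\alpha$ is a root of $\mathfrak p^+$. In both cases the string is good. If $k=0$, the string is active when $\beta(A)>0$. Then either $\beta$ is a root of $\mathfrak p^-$, or $\beta$ is compact and $\beta(f)=-\epsilon\beta(A)<0$. This proves (C4a).

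Since $A$ is regular, for each root $\gamma\ne\pm\alpha$ one of the strings through $\gamma$ and $-\gamma$ is active. This gives (C2). Finally, $\delta(G)=\dim G-3\,\mathrm{rk}\,\mathfrak g_{\mathbb C}>0$.

### 5.2. The groups $\mathrm{SO}(n,1)$

Let $n=2r$ or $2r+1$, with $r\geq2$. The non-compact roots of $G'=\mathrm{SO}_0(2r,1)$ are the $\pm e_i$. Take
$$\alpha=e_1,\qquad A=(1,\dots,1),\qquad B=(1,-3,-4,\dots,-r-1),\qquad f=(0,1,\dots,1).$$
The strings are $\pm e_j-e_1$ for $j\geq2$, with $k=2$, and the roots of $\mathfrak{so}(n-2)$, with $k=0$. All are compact. The algebra $\mathfrak l$ is the sum of $\mathrm{Lie}(T)$ and $\mathfrak{so}(2,1)$ or $\mathfrak{so}(3,1)$.

The active strings are $-e_i-e_j$ for $1\leq i<j$, and also $-e_j$ for $j\geq 2$ when $n$ is odd. They are good, which gives (C4a). The weights $\alpha$ and $-e_1-e_j$ generate $\mathbb Z^r$, which gives (C2). Finally, $\delta=r^2-r$ for $n=2r$, and $\delta=r^2+r-2$ for $n=2r+1$.

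### 5.3. The groups $\mathrm{Sp}(p,q)$

Let $p\geq q$, and use coordinates $(x_1,\dots,x_p;y_1,\dots,y_q)$ in which the non-compact roots are $\pm x_i\pm y_j$. Put $n=p+2$, and take $\alpha=x_1-y_1$ and
$$\begin{aligned}A&=(1,\dots,1;\ 0,\dots,0),\\ B&=(1-n,2,3,\dots,p;\ -n,\dots,-n),\\ f&=(n,-2,-3,\dots,-p;\ n,-2n,\dots,-2n).\end{aligned}$$
Below, the indices $i,i',j$ are at least $2$.

- For $k=2$, the string $2y_1$ is inactive. The string $-2x_1$ is active and good.
- For $k=1$, the strings $y_1\pm y_j$ and $-x_1+y_j$ are inactive. The remaining ones, $y_1\pm x_i$, $-x_1\pm x_i$ and $-x_1-y_j$, are good.
- For $k=0$, the active strings are $x_i+x_{i'}$ (including $2x_i$) and $\pm x_i-y_j$. They are good.

Condition (C1) holds with $[\mathfrak m,\mathfrak m]=\mathfrak{su}(q-1)$, and the list proves (C4a). The weights $\pm x_i-y_j$ provide $2(p-1)\geq q-1$ copies of the dual standard module. The root lattice is generated by $\alpha$ and the active weights $-2x_1$, $y_1+x_i$, $-x_1-y_j$. This proves (C2).

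The centralizers of $A$ and $B$ are $\mathfrak u(p)\oplus\mathfrak{sp}(q)$ and $\mathfrak u(1)^p\oplus\mathfrak u(q)$. Hence $\delta=p^2+4pq-q^2-p-q>0$.

### 5.4. The groups $F_{4(-20)}$ and $E_{6(-26)}$

The compact roots of $F_{4(-20)}$ are $\pm e_i$ and $\pm e_i\pm e_j$. The non-compact ones are $\frac12(\pm e_1\pm e_2\pm e_3\pm e_4)$. Take
$$\alpha=\tfrac12(e_1+e_2+e_3+e_4),\qquad A=(1,1,0,0),\qquad B=(0,0,2,0).$$
In $E_{6(-26)}$, the non-zero weights of $\mathfrak v$ are the short roots, each with the opposite compactness. The strings are as follows.

| in | $k$ | lowest weights | type | active |
|---|---|---|---|---|
| $\mathfrak g'$ | 2 | $-e_i-e_j$ | compact | $i<j\leq3$ |
| $\mathfrak g'$ | 0 | $e_i-e_j$ | compact | $e_3-e_1,\ e_3-e_2$ |
| $\mathfrak g'$, $\mathfrak v$ | 1 | $e_i-\alpha$ | non-compact, compact | $i=3$ |
| $\mathfrak g'$, $\mathfrak v$ | 1 | $-e_i$ | compact, non-compact | none |
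| $\mathfrak v$ | 0 | $\alpha-e_i-e_j$ | compact | $\alpha-e_1-e_2$ |

The non-zero weights of $\mathfrak l$ are $\pm\alpha$ and $\pm(e_1-e_2)$. So (C1) holds for both groups, with $[\mathfrak m,\mathfrak m]=\mathfrak{su}(2)$. The active weights $\pm e_3-e_1$ and $\pm e_3-e_2$ give two standard modules. Together with $\alpha$ and $e_3-\alpha$, they generate the root lattice. This proves (C2). Condition (C3) follows from
$$\delta(F_{4(-20)})=52-22-22-4=4,\qquad\delta(E_{6(-26)})=78-36-30-6=6 .$$

For $F_{4(-20)}$, the vector $f=(2,2,1,-5)$ satisfies (C4a).

For $E_{6(-26)}$, take $f=(1,1,0,-2)$. It vanishes on $\pm\alpha$, $\pm e_3$, $\pm(\alpha-e_3)$, each of multiplicity two, and on $\pm(e_1-e_2)$. Hence $\mathfrak g_1=\mathfrak{sl}_3(\mathbb C)\oplus\mathfrak{su}(2)\oplus\mathfrak u(1)$. On $(\alpha,e_3,\alpha-e_3)$, the values of $A$ are $(1,0,1)$ and those of $B$ are $(1,2,-1)$. All active strings outside $\mathfrak g_1$ are compact with $\beta(f)<0$. So (C4b) holds.

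### 5.5. The group $\mathrm{SL}(3,\mathbb H)$

Use the coordinates $(x_1,x_2;y_1)$ of $\mathfrak{sp}(2,1)$, and take
$$\alpha=x_1-y_1,\qquad A=(1,0;0),\qquad B=(-1,2;-2),\qquad f=(1,1;1).$$
Again the non-zero weights of $\mathfrak v$ are the short roots, with the opposite compactness. Condition (C1) holds with $\mathbb F=\mathbb C$ and $\mathfrak m$ abelian.

The active strings of $\mathfrak g'$ are $-2x_1$ and $x_2-x_1$. With $\alpha$, they generate the root lattice, which gives (C2). The active strings of $\mathfrak v$ are $x_2-x_1$ and the compact string $-x_1-y_1$, which has $k=0$.

We have $\mathfrak g_1=\mathfrak{sl}_3(\mathbb C)\oplus\mathfrak u(1)$. On the roots $(\alpha,x_2-y_1,x_1-x_2)$, the values of $A$ are $(1,0,1)$ and those of $B$ are $(1,4,-3)$. The two active strings outside $\mathfrak g_1$ are good, so (C4b) holds. Finally, $\delta(G')=21-11-5-3=2$ and $\delta(G)=35-17-9-5=4$.

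Since $\mathfrak{sl}_2(\mathbb H)=\mathfrak{so}(5,1)$, Proposition 4.5 now proves Theorem 2 except for $\mathfrak{sl}_n(\mathbb H)$ with $n\geq4$.

## 6. More compact components

Write $n=n_0+2k$ with $n_0\in\{2,3\}$ and $k\geq1$. We transport the components found for $\mathrm{SL}_{n_0}(\mathbb H)$ to $\mathrm{SL}_n(\mathbb H)$. The operation is the series connection of linear systems theory, and it is in the spirit of Katz's convolution of local systems. Eigenvalues of quaternionic matrices are taken in the underlying complex representation.

### 6.1. The construction

Let $\mathcal C_N$ be given by Proposition 4.5, for the data of Section 5.2 (for $\mathfrak{so}(5,1)$) or of Section 5.5. Take $N$ prime to $m$. Put $\zeta=e^{2\pi i/\ell}$ and $\xi=e^{2\pi i/m}$. We lift the images of $b$ and $c$ to matrices $\mathsf b,\mathsf c\in\mathrm{SL}_{n_0}(\mathbb H)$. For both sets of data:

- $\mathsf c\mathsf b^{-1}$ is conjugate to $\mathrm{diag}(\zeta,1,\dots,1)$;
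- the eigenvalues of $\mathsf b$ are $\xi^{\pm1}$ and $\xi^{\pm2}$;
- the eigenvalues of $\mathsf c$ have negative real part or are close to $\xi^{\pm2}$;
- $\mathsf c^N=s$, for a sign $s$ which is constant on $\mathcal C_N$.

In particular $\mathsf c-\mathsf b=uv$ for a column $u$ and a row $v$.

Let $\mathsf b_1\in\mathrm{SO}(2)^k$ have eigenvalues $\xi^{\pm3},\dots,\xi^{\pm(k+2)}$. If $u_1\in\mathbb R^{2k}$ is a cyclic vector, the characteristic polynomial of $\mathsf b_1+u_1v_1$ is an affine bijection from real rows $v_1$ to real monic polynomials of degree $2k$. So we can choose $v_1$ such that the eigenvalues of $\mathsf c_1=\mathsf b_1+u_1v_1$ are $N$-th roots of $s$ which converge to those of $\mathsf b_1$ as $N\to\infty$. After rescaling, both $u_1$ and $v_1$ tend to $0$. Since $\det\mathsf c_1=\det\mathsf b_1=1$, we have $v_1\mathsf b_1^{-1}u_1=0$.

Define
$$\tilde{\mathsf b}=\begin{pmatrix}\mathsf b&-uv_1\\0&\mathsf b_1\end{pmatrix},\qquad\tilde{\mathsf c}=\begin{pmatrix}\mathsf c&0\\u_1v&\mathsf c_1\end{pmatrix}.\tag{3}$$
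Then $\tilde{\mathsf c}-\tilde{\mathsf b}=\tilde u\tilde v$, with $\tilde u=\binom u{u_1}$ and $\tilde v=(v,v_1)$. A direct computation gives
$$1+\tilde v\tilde{\mathsf b}^{-1}\tilde u=(1+v\mathsf b^{-1}u)(1+v_1\mathsf b_1^{-1}u_1)=1+v\mathsf b^{-1}u.\tag{4}$$
Hence $\tilde{\mathsf a}=\tilde{\mathsf c}\tilde{\mathsf b}^{-1}$ is conjugate to $\mathrm{diag}(\zeta,1,\dots,1)$. The diagonal blocks of each matrix in (3) have disjoint spectra, so $\tilde{\mathsf b}^m=1$ and $\tilde{\mathsf c}^N=s$.

We have obtained a representation of $\Gamma_N$ into $G=\mathrm{PSL}_n(\mathbb H)$. Replacing $(u,v)$ by $(u\lambda,\lambda^{-1}v)$, with $\lambda\in\mathbb H^*$, only conjugates it. Let $\tilde{\mathcal C}$ be the set of all conjugates of these representations, as $(\mathsf b,\mathsf c)$ ranges over $\mathcal C_N$. It is connected, and compact modulo conjugation.

### 6.2. End of the proof of Theorem 2

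**Proposition 6.1.** *If $\mathcal U$ is small and $N$ is large, then $\tilde{\mathcal C}$ is a higher Teichmüller component.*

*Proof.* **It is closed.** Suppose that a proper non-zero subspace $W\subset\mathbb H^n$ is invariant. Then $\tilde v|_W=0$ or $\tilde u\in W$. So $\tilde{\mathsf b}$ and $\tilde{\mathsf c}$ agree on $W$ or on $\mathbb H^n/W$. But they have no common eigenvalue, because $N$ is prime to $m$ and $\tilde{\mathsf b}$ has no real eigenvalue. The representations are thus irreducible, and Section 2.1 applies.

**It is open.** Consider a representation of $\Gamma_N$ close to (3). Its generators stay in the same conjugacy classes. Take the spectral subspace of its first matrix for the eigenvalues of $\mathsf b$, and that of its second matrix for the eigenvalues of $\mathsf c_1$. After a small conjugation, these are $\mathbb H^{n_0}\oplus0$ and $0\oplus\mathbb H^{2k}$. The difference of the two matrices has rank one. So the representation again has the form (3), with nearby quaternionic data, which we denote by primes.

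Let $p$ and $q$ be the real characteristic polynomials of $\mathsf b_1$ and $\mathsf c_1$. Then $p(\mathsf b_1')=q(\mathsf c_1')=0$. The vectors $\mathsf b_1'^{\,i}u_1'$, for $0\le i<2k$, form a basis of $\mathbb H^{2k}$. After a small change of basis we therefore have $(\mathsf b_1',u_1')=(\mathsf b_1,u_1)$. In the basis $(\mathsf b_1^iu_1)$, the equation
$$q(\mathsf b_1+u_1v_1')\,u_1=0$$
is a triangular system which determines the quaternions $v_1'\mathsf b_1^iu_1$ one after the other. Hence $v_1'=v_1$. By (4), the pair $(\mathsf b',\mathsf c')$ now defines a representation of $\Gamma_N$. It is close to $(\mathsf b,\mathsf c)$, so it lies in $\mathcal C_N$.

Thus $\tilde{\mathcal C}$ is a connected component. The same two spectral subspaces recover the class of $(\mathsf b,\mathsf c)$ from that of $(\tilde{\mathsf b},\tilde{\mathsf c})$. So $\tilde{\mathcal C}$ is not a single conjugacy class.

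**It consists of Anosov representations.** Let $\chi(a)=1$ and $\chi(b)=\mathsf b_1$. Choose representatives as in Proposition 4.5(2), with $|u|=1$. Then (3) is close to $\rho_0\oplus\chi$. The spectra of $\mathsf c$ and $\mathsf c_1$ are uniformly separated, and $\mathsf b_1$ has simple spectrum on $\mathbb C^{2k}$. So a small conjugation puts $\tilde{\mathsf c}$ in $\iota(c_N)(T\times\mathrm{SO}(2)^k)$. Lemma 3.1 applies to $\rho_0\oplus\chi$ and gives the claim.

**It contains a Zariski dense representation.** Apply the construction to the $\rho_N$ of Proposition 4.5(3). We obtain $\tilde\rho_N\to\rho_\infty\oplus\chi$, which we regard as representations on $\mathbb C^{2n}$.

For large $N$, the representation $\tilde\rho_N$ is not self-dual, since $\chi$ is self-dual and $\rho_\infty$ is not. It is also irreducible over $\mathbb C$. Otherwise, being irreducible over $\mathbb H$, it would have the form $W\oplus\overline W$. In the limit, every self-conjugate constituent would then have even multiplicity, whereas $\rho_\infty$ has multiplicity one.

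The logarithms of $\tilde{\mathsf a}$ and $\tilde{\mathsf b}$ thus generate an irreducible subalgebra of $\mathfrak{sl}_{2n}(\mathbb C)$ containing a conjugate of $\mathrm{diag}(1,0,\dots,0,-1)$. By a theorem of Kostant [Ka, Theorem 1.2], such a subalgebra is $\mathfrak{sl}_{2n}$, $\mathfrak{so}_{2n}$ or $\mathfrak{sp}_{2n}$. The last two would make $\tilde\rho_N$ self-dual. As in Lemma 4.4, the logarithms normalize the non-zero Lie algebra of the Zariski closure. So $\tilde\rho_N$ is Zariski dense. ∎

This concludes the proof of Theorem 2.

## 7. Proof of Theorem 1

### 7.1. Non-complex groups

By the classification of real forms, a non-complex $\mathfrak g$ not covered by Theorem 2 is split, or is $\mathfrak{so}(p,q)$ with $3\leq p\leq q-2$, or is one of $\mathfrak e_{6(2)}$, $\mathfrak e_{7(-5)}$, $\mathfrak e_{8(-24)}$. All of these carry a $\Theta$-positive structure. The associated magical $\mathfrak{sl}_2$ has a compact centralizer $C$, with Lie algebra $0$, $\mathfrak{so}(q-p+1)$, $\mathfrak{su}(3)$, $\mathfrak{sp}(3)$, $\mathfrak f_4$ respectively [BCGGO].

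Let $\Gamma$ be a closed surface group of genus $g\geq2$. Multiply a Fuchsian representation into the magical $\mathrm{SL}_2(\mathbb R)$ by a representation with dense image in $C^0$. By [BCGGO, Theorems A and E] and [GLW], the component of the resulting representation consists of irreducible $\Theta$-Anosov representations.

This representation has finite centralizer. So $\mathrm{Hom}(\Gamma,G)$ is smooth of dimension $(2g-1)\dim G>\dim G$ near it [Go]. A nearby representation which is not Zariski dense lies in a proper reductive algebraic subgroup $H$, and there are countably many conjugacy classes of these. By the same dimension formula for $H$, each class contributes a set of dimension at most $(2g-2)\dim H+\dim G$. The component therefore contains Zariski dense representations.

### 7.2. Complex groups

Let $G$ be complex. Let $\mathcal C$ be a component of $P$-Anosov representations containing a Zariski dense $\rho$. It is a connected complex affine variety. Let $V$ be a holomorphic irreducible $G$-module whose highest weight line has stabilizer $P$.

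If $\gamma\in\Gamma$ has infinite order, then for each $\rho'\in\mathcal C$ the operator $\rho'(\gamma)$ has a unique eigenvalue $\lambda(\rho')$ of largest modulus on $V$, and this eigenvalue is simple. The function $1/\lambda$ is holomorphic on $\mathcal C$ and bounded by $1$, so it is constant. Hence $\rho'\mapsto\mathrm{tr}_V\rho'(\gamma)$ is bounded, and therefore constant. The same is true when $\gamma$ has finite order.

Since $\rho$ is irreducible on $V$, every $\rho'\in\mathcal C$ is conjugate to $\rho$ in $\mathrm{GL}(V)$. By Zariski density, the conjugating element normalizes $G$. As $G$ has finitely many outer automorphisms, $\mathcal C$ is a finite union of closed conjugacy classes. Being connected, it is a single class. This concludes the proof of Theorem 1. ∎
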